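\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\lsp}{\mathfrak{sp}}
\newcommand{\lh}{\mathfrak{h}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ve}{\varepsilon}
\newcommand{\w}{\omega}
\renewcommand{\d}{\mathrm{d}}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\newtheorem{rem}{Remark}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}

\begin{document}

\title[Ambient metrics with symplectic holonomy]{Rank two distributions and ambient metrics with symplectic holonomy}
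\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every real analytic, bracket generating rank two distribution of growth $(2,3,5,\dots)$, in any dimension $m+3\ge5$, we attach an Einstein metric of dimension $4m$ and a Ricci-flat cone over it. The holonomy of the cone is always the full symplectic group. The Einstein metric has full (para-)quaternionic K\"ahler holonomy, with the single exception of Hilbert's equation $z'=(y'')^2$. These metrics solve a boundary value problem: we determine which analytic fields of Legendrian cones on a contact manifold bound a quaternionic K\"ahler metric asymptotic to the c-map, and we prove that this metric is unique.
\end{abstract}

\maketitle

\section{Introduction}

In Ref.~\cite{nurowski} Nurowski associated a conformal class of signature $(3,2)$ with every $(2,3,5)$-distribution. Leistner and Nurowski \cite{ln} found an explicit family of such classes whose Fefferman--Graham ambient metrics \cite{fg} have holonomy $\mathrm G_{2(2)}$, and Graham and Willse \cite{gw} proved that this is the generic behaviour in the analytic category. In this way the Monge equations
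\begin{equation}\label{monge}
z'=F(x,y,y',\dots,y^{(m)},z),\qquad F_{y^{(m)}y^{(m)}}\neq0,
\end{equation}
of order $m=2$ produce Ricci-flat metrics of special holonomy.

The construction depends on the group $\mathrm G_2$ and is confined to dimension five. However, for every $m\ge2$ equation \eqref{monge} defines a bracket generating rank two distribution $D$ in dimension $m+3$, whose derived distributions $D^2=D+[D,D]$ and $D^3=D^2+[D,D^2]$ have rank $3$ and $5$. We show that all these distributions have ambient metrics of special holonomy, and we determine the holonomy without any genericity assumption on $D$.

The abnormal extremals of $D$ form, locally, a contact manifold of dimension $2m+1$. It carries a field of Legendrian cones, the \emph{cone structure of $D$} (Section \ref{distsec}). The role of the conformal infinity is played by the space of \emph{nondegenerate pairs} of directions in one cone. A pair is \emph{split} if both directions are real, and \emph{quaternionic} if they are complex conjugate. The role of the Poincar\'e metric is played by a \emph{filling}, a quaternionic K\"ahler metric with prescribed asymptotics near a given pair (Definition \ref{filldef}). By analogy with \cite{fg} we call the Ricci-flat Swann cone over a filling its \emph{ambient metric}. Our main result is

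\begin{theo}\label{main}
Let $D$ be a real analytic, bracket generating rank two distribution on a connected manifold $M$ of dimension $m+3\geq5$, with $D^2$ of rank $3$ and $D^3$ of rank $5$. At every point $x_0$ of an open dense subset of $M$ the cone structure of $D$ has nondegenerate pairs of both types. For every such pair the following holds.
\begin{enumerate}
\item There is a filling $g$, and it is unique. It is an Einstein metric of signature $(2m,2m)$ for a split pair, and of signature $(4k,4l)$, $k+l=m$, for a quaternionic pair. If $\dim M$ is $5$ or $6$, the pair can be chosen so that $g$ is positive definite.
\item The ambient metric has holonomy algebra $\lsp(2m+2,\RR)$, respectively $\lsp(k,l+1)$.
\item The holonomy algebra of $g$ is $\lsp(2m,\RR)\oplus\mathfrak{sl}(2,\RR)$, respectively $\lsp(k,l)\oplus\lsp(1)$, unless $m=2$ and $D$ is locally equivalent to the distribution of $z'=(y'')^2$. In that case $g$ is locally symmetric.
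\item The Killing algebra of $g$ is isomorphic to the algebra of germs at $x_0$ of infinitesimal symmetries of $D$. If the split fillings of two distributions are related by an isometry that is analytic up to the boundary, then the distributions are equivalent on open subsets.
\end{enumerate}
\end{theo}

We prove the theorem now, quoting results from the body of the paper.

\begin{proof}
We use the following statements about holomorphic Legendrian cone structures on a contact manifold of dimension $2m+1\ge5$.
\begin{enumerate}
\item[(A)] A nondegenerate pair of cone structures has a filling if and only if both satisfy a first order integrability condition. The filling is unique (Theorem~\ref{dirichlet}).
\item[(B)] The ambient metric of every filling has holonomy algebra $\lsp(2m+2,\CC)$. If each of the two cones spans the contact plane, then the filling is locally symmetric or has holonomy algebra $\lsp(2m,\CC)\oplus\mathfrak{sl}(2,\CC)$ (Theorem \ref{holonomy}).
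\item[(C)] The Killing fields and the isomorphisms of fillings that preserve the quaternionic structure come from the cone structures (Proposition \ref{killing}).
\end{enumerate}
They are linked to distributions by
\begin{enumerate}
\item[(D)] The cone structure of $D$ is integrable, spans the contact plane and has nondegenerate pairs of both types (Proposition \ref{pairs}). It has the same symmetries as $D$ and determines $D$ (Proposition \ref{recover}).
\end{enumerate}
Statements (A) and (D) give (1); the signatures are computed in Propositions \ref{real} and \ref{pairs}. The holonomy algebra of a real analytic metric is a real form of that of its complexification. Hence (B) gives (2).

To prove (3), suppose that $g$ is locally symmetric. Its transvections preserve the quaternionic structure, so by (C) and (D) the distribution has at least $4m$ independent infinitesimal symmetries. For $m\ge3$ this contradicts the upper bound $2m+5$ of Doubrov and Zelenko \cite{dz}. For $m=2$ it forces $D$ to be flat, that is, locally equivalent to the distribution of $z'=(y'')^2$, since otherwise there are at most seven symmetries \cite{cartan,kt}. Conversely, the flat distribution has a locally symmetric filling, modelled on $\mathrm G_2^\CC/\mathrm{SO}(4,\CC)$ (Proposition \ref{flat}). In all other cases (B) applies.

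In both cases of (3), exactly one simple ideal of the complexified holonomy algebra acts as a sum of two-dimensional representations, and it defines the quaternionic structure. So all isometries and Killing fields preserve this structure, and (4) follows from (C) and (D).
\end{proof}

In particular, every non-flat analytic $(2,3,5)$-distribution yields a Riemannian $8$-manifold with holonomy $\mathrm{Sp}(2)\mathrm{Sp}(1)$. This includes the distributions whose Fefferman--Graham metric has holonomy smaller than $\mathrm G_{2(2)}$. All our metrics are germs along their boundary, and we make no claim about completeness.

The method of smoothing a pair of rational curves to a twistor line is due to LeBrun \cite{lebrun}, who applied it to conformal structures. It was used by Biquard \cite{biquard} and Duchemin \cite{duchemin} for quaternionic contact structures. Dufour \cite{dufour} applied it to $(2,3,5)$-distributions, so for $m=2$ the existence of the metric in Theorem \ref{main} is his. To our knowledge, the existence in all higher dimensions and the general statements (A)--(C) are new. Statement (A) solves a local, quaternionic K\"ahler case of the problem of filling boundary structures of higher rank by Einstein metrics, raised in \cite{bm}. We also use the theory of Jacobi curves \cite{dz,dayz} and ideas from the study of contact lines \cite{kebekus,hwang,ht}.

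\section{The quaternionic K\"ahler filling of a pair of cone structures}\label{fillsec}

Unless we say otherwise, all objects are holomorphic germs, and $m\ge2$. We refer to \cite{salamon,lebrun,be} for the following facts. A metric $g$ of nonzero scalar curvature in dimension $4m$ is \emph{quaternionic K\"ahler} if locally its tangent bundle, its metric and its Levi-Civita connection are those of a tensor product $E\otimes S$ of symplectic bundles with connection, of rank $2m$ and $2$. Symplectic frames give a coframe and a \emph{normalised triple} of K\"ahler forms,
\begin{equation}\label{triple}
\begin{split}
\zeta^{-1}\Omega_-+\Omega_0+\zeta\,\Omega_+&=\zeta^{-1}\sum_{i=1}^m(\alpha_i+\zeta\beta_i)\wedge(\alpha_i'+\zeta\beta_i'),\\
g&=\sum_{i=1}^m(\beta_i\alpha_i'-\alpha_i\beta_i').
\end{split}
\end{equation}
The metric is a rational function of the triple: $g(X,X)=-\Omega_+(Y,X)$, where $\Omega_0(Y,\cdot)=\Omega_-(X,\cdot)$. On $\PP(S)$, with fibre coordinate $\zeta$, the horizontal distribution is the kernel of
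\begin{equation}\label{conn}
\cA=\d\zeta/\zeta+\Gamma_0+\zeta\,\Gamma_++\zeta^{-1}\Gamma_-.
\end{equation}
The $1$-forms $\Gamma_j$ are the unique solution of the linear equations
\begin{equation}\label{bianchi}
\d\Omega_0=2(\Omega_+\wedge\Gamma_--\Omega_-\wedge\Gamma_+),\qquad
\d\Omega_\pm=\pm(\Omega_\pm\wedge\Gamma_0-\Omega_0\wedge\Gamma_\pm).
\end{equation}
The curvature of $\cA$, given by
\begin{equation}\label{curv}
\d\Gamma_0+2\Gamma_+\wedge\Gamma_-,\qquad \d\Gamma_\pm\mp\Gamma_0\wedge\Gamma_\pm,
\end{equation}
is a constant multiple of $(\Omega_0,\Omega_\pm)$. In particular $\d\cA$ has rank $2m$ on $\ker\cA$.

Conversely, let $(Z,H)$ be a contact manifold of dimension $2m+1$ with contact form $\theta:TZ\to L=TZ/H$. A \emph{twistor line} is a smooth rational curve of $L$-degree two that is nowhere tangent to $H$ and has normal bundle $\cO(1)^{2m}$. By LeBrun's theorem the space of twistor lines is quaternionic K\"ahler. Its universal curve is $\PP(S)$, the pullback of $\theta$ is proportional to $\cA$, and we may take the curvature \eqref{curv} as normalised triple.

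Now we describe the boundary data. Let $(Z_0,H)$ be a contact manifold. We use Darboux coordinates $(\xi,\varphi)\in\CC^{2m}\times\CC$, in which
\[\theta=\d\varphi+\tfrac12\w(\xi,\d\xi),\]
and we identify each contact plane with $(\CC^{2m},\w)$ by means of $\d\xi$.

\begin{de}
A \emph{cone structure} is a submanifold $\cU\subset\PP H$ that submerses to $Z_0$ and whose fibres are Legendrian. This means that the affine tangent space $T_a\subset H_z$ of the fibre at each point $[a]$ is Lagrangian. Let $\cT\subset\cD\subset T\cU$ be the preimages of $T_a\subset a^\perp\subset H_z$. We call $\cU$ \emph{integrable} if
\[[\cT,\cT]\subset\cD.\]
Two germs $(\cU,[a])$ and $(\cU',[b])$ over the same point $z$ form a \emph{nondegenerate pair} if $\w(a,b)\ne0$ and $T_a\cap T_b=0$.
\end{de}

For a nondegenerate pair let $\Delta=\cU\times_{Z_0}\cU'$, a manifold of dimension $4m-1$. Choose coordinates $x$ on the fibres of $\Delta\to Z_0$, and maps $a,b:\Delta\to\CC^{2m}$ with $\w(a,b)=1$ that represent the two directions. Then
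\[\CC^{2m}=\CC a\oplus\CC b\oplus A\oplus B,\qquad A=T_a\cap b^\perp,\quad B=T_b\cap a^\perp,\]
and $\w$ pairs $A$ with $B$. On the product of $\Delta$ with a disc with coordinate $s=\ve^2$ we use the coframe
\[\rho=\d\ve/\ve,\qquad \tau=\theta/\ve^2,\qquad \eta=\d\xi/\ve,\qquad \d x.\]
A form is $O(\ve^k)$ if its coefficients in this coframe are $\ve^k$ times functions that are holomorphic at $\ve=0$. Exterior differentiation preserves this property. We define $\lambda,\mu,\eta_A,\eta_B$ by
\[\eta=-\mu\,a+\lambda\,b+\eta_A+\eta_B,\]
we put $\nu=\w(b,\d a)$, and we write $Da$ for the $A$-component of $\d a$ and $Db$ for the $B$-component of $\d b$. For small $\ve$ the forms $\rho,\tau,\lambda,\mu,\eta_A,\eta_B,Da,Db$ are again a coframe. The model triple is
\begin{equation}\label{model}
\begin{split}
\Omega_0^\circ&=2\rho\wedge\tau+\lambda\wedge\mu-\w(\eta_A\wedge\eta_B)-\w(Da\wedge Db),\\
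\Omega_+^\circ&=(\rho-\tau)\wedge\lambda-\w(Da\wedge\eta_B),\\
\Omega_-^\circ&=(\rho+\tau)\wedge\mu-\w(\eta_A\wedge Db).
\end{split}
\end{equation}
In the appendix we check that it has the form \eqref{triple}, with metric
\begin{equation}\label{gmodel}
g^\circ=\rho^2-\tau^2+\lambda\mu+\w(\eta_A,\eta_B)-\w(Da,Db),
\end{equation}
and that up to $O(\ve)$ it is the curvature of the connection
\begin{equation}\label{gamma}
\Gamma_0^\circ=-\tau-\nu,\qquad\Gamma_+^\circ=-\lambda,\qquad\Gamma^\circ_-=-\mu.
\end{equation}
If $a$ and $b$ do not depend on $z$, then \eqref{gmodel} is the complexified c-map metric of Ferrara and Sabharwal \cite{fs}, and \eqref{gamma} is its twistor connection, compare \cite{npv}.

\begin{de}\label{filldef}
A \emph{filling} of a nondegenerate pair is a quaternionic K\"ahler structure on the complement of $\Delta=\{s=0\}$ that has a normalised triple $\Omega_j=\Omega_j^\circ+O(\ve)$, with $\Omega_0$ even and $\Omega_\pm$ odd in $\ve$. Here any choice of $\xi,\varphi,x,a,b$ is allowed.
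\end{de}

\begin{theo}\label{dirichlet}
A nondegenerate pair of cone structures has a filling if and only if both cone structures are integrable. Any two fillings are related by a germ of biholomorphism that is the identity on $\Delta$ and preserves the quaternionic K\"ahler structure.
\end{theo}

We first construct fillings from rational curves. A \emph{line} in a contact manifold $Z$ is a smooth rational curve $\ell$ of $L$-degree one on which $TZ$ is globally generated. It is tangent to $H$, since $\theta|_{T\ell}$ is a section of $\cO(-1)$. Let $\hat Z=L^*\setminus0$ be the symplectisation and $\hat T=T\hat Z/\CC^*$. The bundle $\hat T$ on $Z$ has an $L$-valued symplectic form and the Euler section $e$, with $\hat T/e=TZ$ and $e^\perp/e=H$. The next lemma is well known, see \cite{kebekus,hwang}.

\begin{lem}\label{lines}
On a line we have $\hat T|_\ell\cong\cO(1)^{m+1}\oplus\cO^{m+1}$. The subbundle $\Lambda=\cO(1)^{m+1}$ is Lagrangian and contains $e$. With $T=\Lambda/e$, the filtration
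\[T\ell\subset T\subset(T\ell)^\perp\subset H|_\ell\]
has the quotients $\cO(2)$, $\cO(1)^{m-1}$, $\cO^{m-1}$, $\cO(-1)$. Near each $z\in\ell$, the tangent directions of the deformations of $\ell$ form a cone structure whose affine tangent space at $T_z\ell$ is $T_z$.
\end{lem}

\begin{proof}
As an extension of $TZ|_\ell$ by $\cO$, the bundle $\hat T|_\ell$ has no negative summand. It is isomorphic to $\hat T^*|_\ell\otimes\cO(1)$, which gives the splitting. Any pairing $\cO(1)\times\cO(1)\to\cO(1)$ vanishes, so $\Lambda$ is Lagrangian. The cone over $\ell$ is $\CC^2\setminus0$. Its tangent spaces give a subbundle $\cO(1)^2\subset\Lambda$ containing $e$. This determines the first two quotients, and the others follow by duality. The normal bundle of $\ell$ is $\cO(1)^{m-1}\oplus\cO^{m+1}$. Hence lines pass through all points near $z$, those through one point form a manifold of dimension $m-1$, and the map to their tangent directions is an immersion with the stated tangent space.
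\end{proof}

\begin{prop}\label{smoothing}
Let $C_0=\ell\cup\ell'$ be the union of two lines that meet in one point $z$, and suppose that their cone structures form a nondegenerate pair at $z$. Then the smooth curves near $C_0$ are twistor lines, and they form a filling of this pair.
\end{prop}

\begin{proof}
The bundle $TZ|_{C_0}$ is globally generated, and $H^1(C_0,TZ(-q))=0$ for every smooth point $q$. Deformation theory \cite[II.1, II.7]{kollar} gives the following. The deformations of $C_0$ form a manifold $\cN$ of dimension $4m$. The universal curve $\cC\to\cN$ is the family of conics $uv=s$, completed at infinity, where $s$ is a coordinate on $\cN$. On no fibre does $TZ$ have a negative summand. The map $\ev:\cC\to Z$ is a submersion, and so are its restrictions to the two components of $\{s=0\}$ and to their intersection. The hypersurface $\{s=0\}\subset\cN$ consists of pairs of intersecting lines, so by Lemma \ref{lines} it is $\Delta$.

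Near the node, every function on $\cC$ is a series in $1,u^k,v^k$ $(k\geq1)$ whose coefficients are functions on $\cN$. Let $(\xi_0,\varphi_0)$ be the constant terms of $\ev=(\xi,\varphi)$. On $\Delta$ they are the coordinates of the node. So $s,\xi_0,\varphi_0$ and an extension of $x$ are coordinates on $\cN$, and we form $\rho,\tau,\eta$ from them. Put
\[\tilde\xi=\xi-\xi_0,\qquad\tilde\varphi=\varphi-\varphi_0+\tfrac12\w(\xi_0,\tilde\xi).\]
These functions have no constant term, and
\begin{equation}\label{pull}
\ev^*\theta=\ve^2\tau+\w(\tilde\xi,\d\xi_0)+\d\tilde\varphi+\tfrac12\w(\tilde\xi,\d\tilde\xi).
\end{equation}
On $\Delta$, the coefficients of $u$ and $v$ in $\tilde\xi$ are tangent to the two lines. After rescaling $u$, $v$ and $s$ they equal $a$ and $b$. Along the line $v=0$ the form $\theta$ vanishes, so $\d\tilde\varphi=-\frac12\w(\tilde\xi,\d\tilde\xi)=O(u^2)\d u$ there, and similarly along $u=0$. Hence the coefficients of $u,v,u^2,v^2$ in $\tilde\varphi$ are divisible by $s$.

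Now substitute $u=\ve\zeta$ and $v=\ve/\zeta$ with $\frac12<|\zeta|<2$, and add $\d\zeta/\zeta$ to the coframe. Then $\tilde\varphi=O(\ve^3)$ and $\tilde\xi=\ve(\zeta a+\zeta^{-1}b)+O(\ve^2)$. Since the cones are Legendrian, $\w(a,\d a)$ and $\w(b,\d b)$ are $O(\ve)$. Also $\w(a,\d b)=\nu$. Thus \eqref{pull} becomes
\[\ve^{-2}\,\ev^*\theta=-\d\zeta/\zeta+\tau+\nu+\zeta\lambda+\zeta^{-1}\mu+O(\ve).\]
For small $\ve\neq0$, the restriction of $\theta$ to a fibre $C$ is therefore a nonzero section of $T^*C\otimes L\cong\cO$, so it vanishes nowhere. Consequently $\ker\ev^*\theta$ is a connection on the family of smooth fibres, and it has the form \eqref{conn}. The last formula shows that $\Gamma_j=\Gamma_j^\circ+O(\ve)$. The involution $(\ve,\zeta)\mapsto(-\ve,-\zeta)$ fixes $u$ and $v$, so $\Gamma_0$ is even and $\Gamma_\pm$ are odd. By the appendix the curvature is $\Omega_j=\Omega_j^\circ+O(\ve)$, and it has the required parity.

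It remains to determine the normal bundle of $C$. It is isomorphic to $H|_C$, it has no negative summand, and it is isomorphic to its dual twisted by $\cO(2)$. So its summands have degree $0$, $1$ or $2$, with as many of degree $0$ as of degree $2$. The curvature, evaluated on two sections of $H|_C$, is their symplectic product up to a constant factor. A summand $\cO(2)$ would have a section with a double zero at $\zeta=\infty$, and this section would lie in the kernel of $\Omega_0$. But $\Omega_0$ is nondegenerate for small $\ve$, because $\Omega_0^\circ$ is. Hence $C$ is a twistor line.
\end{proof}

To pass from cone structures to lines, consider the $\PP^1$-bundle $P=\PP(\cD^\perp)\subset\PP T^*\cU$ over $\cU$. With $\lambda_a=\w(a,\d\xi)$, its Liouville form is $\Theta=\theta+u\lambda_a$, where $u\in\CC\cup\{\infty\}$.

\begin{lem}\label{pencil}
At every point of $P$ the rank of $\d\Theta$ on $\ker\Theta$ is at least $2m$. It equals $2m$ everywhere if and only if $\cU$ is integrable.
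\end{lem}

\begin{proof}
This rank exceeds that of $(\d\theta+u\,\d\lambda_a)|_\cD$ by two. For $u=0$ the latter rank is $2m-2$. Let $u\ne0$, with the obvious reading for $u=\infty$. A vector $Y$ tangent to a fibre of $\cU\to Z_0$ is in the kernel of $\d\theta$, and $\d\lambda_a(Y,\cdot)=\w(Ya,\d\xi)$. So the vertical space, which has dimension $m-1$, is orthogonal to $\cT$ and is paired perfectly with $\cD/\cT$. Hence the rank on $\cD$ is $2m-2$ plus the rank on $\cT$. On $\cT$ we have $\d\theta=0$, and $\d\lambda_a$ vanishes on $\cT$ exactly if $[\cT,\cT]\subset\cD$.
\end{proof}

Suppose that $\d\Theta$ has constant rank $2m$ on $\ker\Theta$, for some nowhere vanishing $1$-form $\Theta$ with values in a line bundle. Then its kernel is a foliation whose local leaf spaces are contact manifolds of dimension $2m+1$. Along a compact curve that embeds into each local leaf space, these glue to a germ of a contact manifold containing the curve. We call it the \emph{leaf space along the curve}.

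\begin{proof}[Proof of Theorem \ref{dirichlet}]
Let $\cU$ be integrable. Since $\d\Theta(\partial_u,\cdot)=\lambda_a$, the fibres of $P\to\cU$ are transverse to the foliation of Lemma \ref{pencil}. Take the leaf space along the fibre over the base point. The fibres have $L$-degree one in it. On each of them the tangent bundle of the leaf space is a quotient of $TP$, so it is globally generated. Hence the fibres are lines. On the section $u=0$ we have $\Theta=\theta$. This identifies $Z_0$ with the germ of the leaf space at the point $u=0$, and the fibre over $[a]$ has the tangent direction $a$ there. So the cone structure of these lines is $\cU$. We do the same for $\cU'$ and glue the two leaf spaces along $Z_0$. The result is a contact manifold $Z$ containing $C_0=\ell\cup\ell'$, which depends only on the pair. Proposition \ref{smoothing} gives a filling $\cN$.

Conversely, let $\cN'$ be any filling. The curvature of \eqref{gamma} is $\Omega^\circ_j+O(\ve)$, so by the Bianchi identity $\Gamma^\circ_j$ and $\Omega_j$ satisfy \eqref{bianchi} up to $O(\ve)$. These linear equations remain injective at $\ve=0$. Hence $\Gamma_j=\Gamma_j^\circ+O(\ve)$, with $\Gamma_0$ even and $\Gamma_\pm$ odd. It follows that the curvature \eqref{curv} equals $\Omega_j$.

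Let $\cC'$ be the family of conics $uv=s$ over $\cN'$. For $s\ne0$ we identify it with $\PP(S)$ by $u=\ve\zeta$. Consider
\[\Theta'=-s\cA=\tfrac12(u\,\d v-v\,\d u)-s\Gamma_0-u\,\ve\Gamma_+-v\,\ve\Gamma_-.\]
By parity, $s\Gamma_0$ and $\ve\Gamma_\pm$ are holomorphic $1$-forms on $\cN'$, also along $\Delta$. Their restrictions to $\Delta$ are
\[-s\Gamma_0=\theta,\qquad-\ve\Gamma_+=\lambda_a+c\,\theta,\qquad-\ve\Gamma_-=\lambda_b+c'\theta,\]
for some functions $c,c'$. So $\Theta'$ is a holomorphic $\cO(1)$-valued form on $\cC'$. On the component $v=0$ of $\{s=0\}$ it restricts to $\theta+u(\lambda_a+c\theta)$. Up to scale, this is the pullback of $\Theta$ under a submersion onto $P$ which is an isomorphism on the fibres $\PP^1$. The same holds for the component $u=0$ and $\cU'$.

For $s\neq0$ the rank of $\d\Theta'$ on $\ker\Theta'$ is $2m$, so it is at most $2m$ everywhere. By Lemma \ref{pencil}, both cone structures are integrable and the rank is constant. The leaf space of $\cC'$ along the central fibre can be computed on the two components of $\{s=0\}$, so it is $Z$. Thus the fibres of $\cC'$ form a deformation of $C_0$ in $Z$. This defines a map $\cN'\to\cN$, which is the identity on $\Delta$. It is transverse to $\Delta$, because the pullback $\cC'$ of $\cC$ is smooth at the node. So it is a germ of biholomorphism. It preserves the connection $\cA$, hence its curvature, hence the metric.
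\end{proof}

Now let $Z_0$ be the complexification of a real analytic contact manifold. A pair is \emph{split} if complex conjugation preserves both germs $\cU$ and $\cU'$, and \emph{quaternionic} if it interchanges them. The construction of $Z$ and $\cN$ commutes with conjugation, so the fixed locus in $\cN$ carries a real metric off $\Delta$. For a quaternionic pair we consider the Hermitian form
\[h(X,X)=\w(X,\bar X)/\w(a,\bar a)\quad\text{on }T_a.\]
It is nondegenerate, and $A$ is the orthogonal complement of $a$.

\begin{prop}\label{real}
The filling of an integrable split pair is para-quaternionic K\"ahler, of signature $(2m,2m)$. The filling of an integrable quaternionic pair is quaternionic K\"ahler on one side of $\Delta$. If $h$ has signature $(l+1,k-1)$, then its signature on this side is $(4k,4l)$, and its scalar curvature is negative.
\end{prop}

\begin{proof}
In the split case all choices can be made real, and the twistor lines have real points. In the quaternionic case we write the conics as $uv=\sigma$, with conjugation $(u,v)\mapsto(\bar v,\bar u)$. The real fibres with $\sigma=-r<0$ have no real points, so the metric is quaternionic K\"ahler there. On $\Delta$, the coefficients of $u$ and $v$ in $\tilde\xi$ are $a_0$ and $\bar a_0$, and we may assume that $\kappa=\w(a_0,\bar a_0)=\pm\mathrm i$. Then $a=a_0/\kappa$, $b=\bar a_0$ and $s=\kappa\sigma$. Substitution in \eqref{gmodel} gives
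\[g^\circ=\frac{\d r^2}{4r^2}+\frac{\theta^2}{r^2}+\frac{|\w(a_0,\d\xi)|^2-h(\d\xi_A,\d\xi_A)}{r}-h(Da_0,Da_0),\]
which has the stated signature. In our normalisation the scalar curvature depends only on $m$, and it is negative for the c-map metrics \cite{fs}.
\end{proof}

\section{The cone structure of a rank two distribution}\label{distsec}

Let $D$ be as in Theorem \ref{main}. We recall the setting of \cite{dz}, and we complexify without changing the notation. Let
\[\pi:W=\PP\big((D^2)^\perp\setminus(D^3)^\perp\big)\longrightarrow M,\qquad\dim W=2m+2.\]
The Liouville form $\theta$ on $W$ has a characteristic line field $\cK$, whose integral curves are the abnormal extremals. If $X_1,X_2$ span $D$ and $X_3=[X_1,X_2]$, then at $[p]\in W$ the line $\cK$ projects to the span of
\[p([X_2,X_3])X_1-p([X_1,X_3])X_2.\]
In a flow box $Z_0\times\{|t|<t_0\}$ of $\cK$, the factor $Z_0$ is a contact manifold of dimension $2m+1$.

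Let $\cJ=\pi_*^{-1}D\subset TW$. Its Cauchy characteristic distribution is $\ker\pi_*$, because $D^2\neq D$. For fixed $z\in Z_0$, the distributions $\ker\pi_*$ and $\cJ$ project to curves of subspaces
\[V(t)\subset J(t)\subset H_z,\qquad\dim V(t)=m-1,\quad\dim J(t)=m.\]
The space $J(t)$ is Lagrangian, since $p$ annihilates $D^2$. As $\cK\subset\cJ$, derivatives of sections of $V$ lie in $J$.

Write $J^{(i)}$ for the span of the derivatives of sections of $J$ up to order $i$, and put $J^{(-i)}=(J^{(i)})^\perp$. Then $\dim J^{(i)}\le m+i$. A point of $W$ is \emph{regular} if $J^{(m)}=H_z$ there. Day and Zelenko \cite[Theorem 3.1]{dayz} proved that, under our assumptions, there are real regular points over all $x_0$ in an open dense subset of $M$.

We fix a real regular point $(z,0)$ over $x_0$ and a flow box that consists of regular points. In it, $\dim J^{(i)}=m+i$ for $|i|\le m$, and $V=J^{(-1)}$. For $|i|<m$ differentiation maps $J^{(i)}/J^{(i-1)}$ isomorphically onto $J^{(i+1)}/J^{(i)}$. So if $y(t)$ is a real generator of $J^{(1-m)}$, then
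\begin{equation}\label{osc}
J^{(i)}=\mathrm{Span}\big(y,y',\dots,y^{(m-1+i)}\big).
\end{equation}
Define
\[\cU_D=\{(z,t,[a])\mid a\in V(t)\setminus J^{(-2)}(t)\}.\]
The map $(z,t,[a])\mapsto[a]\in\PP H_z$ is an immersion, and by \eqref{osc} the affine tangent space of a fibre is $T_a=V(t)+\CC a'=J(t)$. Hence the germs of $\cU_D$ are cone structures. We call $\cU_D$ the \emph{cone structure of $D$}. A \emph{pair at $x_0$} is a pair of its germs over the point $z$, for some choice of the regular point and the flow box.

\begin{prop}\label{pairs}
Every germ of $\cU_D$ is integrable, and its cone spans $H_z$. There are nondegenerate pairs of both real types. For $m=2$ and $m=3$ there are quaternionic pairs for which $h$ has signature $(1,m-1)$.
\end{prop}

\begin{proof}
Since $T_a=J(t)$, the distribution $\cT$ is the preimage of $D$ under $\cU_D\to M$. So $[\cT,\cT]$ lies in the preimage of $D^2$. A vertical vector $a$ at $[p]\in W$ is represented by a second covector $p'\in(D^2)^\perp$, and $\w(a,\cdot)$ is proportional to $\pi^*p'$ on $\ker\theta$. Hence $\cD$ is the preimage of $\ker p\cap\ker p'\supset D^2$. This proves integrability. The span of a germ of the cone contains $V(t)$ for an open set of parameters $t$, so it is $H_z$ by \eqref{osc}.

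Let $y_i=y^{(i)}(0)$ for $0\le i\le 2m-1$. By \eqref{osc} we have $\w(y_i,y_j)=0$ for $i+j<2m-1$, and differentiation gives $\w(y_i,y_{2m-1-i})=(-1)^ic$ with $c\neq0$. We apply the real linear map $y_i\mapsto\delta^{-i}y_i$ to the curve $y(\delta t)$ and to the form $\delta^{1-2m}\w$, and we let $\delta\to0$. The limit is the curve $(X+tY)^{2m-1}$ in the space of binary forms of degree $2m-1$, with its $\mathrm{SL}(2)$-invariant symplectic form. In the limit, $J^{(i)}(t)$ consists of the multiples of $(X+tY)^{m-i}$. So for $t\neq t'$ we have $J(t)\cap J(t')=0$, and $\w$ pairs $V(t)$ and $V(t')$ perfectly. These conditions are open. Taking the parameters $0,\delta$ gives split pairs.

For the parameters $\pm\mathrm i\delta$ put $U=X+\mathrm iY$. In the limit, $J(\mathrm i)$ has the basis $f_j=U^{2m-1-j}\bar U^j$ with $0\le j\le m-1$. This basis is orthogonal for the Hermitian form $\mathrm i\,\w(f,\bar f)$, and the signs alternate. The vector $a=f_{m-2}$ is not null and lies in $V\setminus J^{(-2)}$, so it defines a nondegenerate quaternionic pair. For $m=2$ the signs of $h$ are $(+,-)$, and for $m=3$ they are $(-,+,-)$. All this persists for small $\delta>0$.
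\end{proof}

\begin{prop}\label{recover}
The germs at $z$ of contact vector fields that preserve a given germ of $\cU_D$ form a Lie algebra isomorphic to the algebra of germs at $x_0$ of symmetries of $D$. Such a field preserves all germs of $\cU_D$ over $z$. If germs of $\cU_D$ and $\cU_{\tilde D}$ are equivalent, then so are the germs of $D$ and $\tilde D$ at the underlying points. These correspondences commute with conjugation.
\end{prop}

\begin{proof}
The map $j:(z,t)\mapsto J(t)$ immerses the flow box into the bundle of Lagrangian Grassmannians of $H$. Since $T_a=J(t)$, a germ of $\cU_D$ determines a germ of $j(W)$, together with its tautological distribution $\cJ$. The quotient of $\cJ$ by its Cauchy characteristics is $D$. This proves the statement about equivalences.

If the lift of a contact vector field is tangent to $j(W)$ near one point $(z,t)$, then by analytic continuation it is tangent near all of them. In that case it preserves $V=J^{(-1)}$ and all germs of $\cU_D$ over $z$. It also induces a vector field on $W$ near $(z,0)$ that preserves $\cJ$, and this descends to a symmetry of $D$ near $x_0$. Conversely, a symmetry of $D$ lifts to $W$ and descends to a contact vector field that is tangent to $j(W)$. The two constructions are inverse to each other, because a point of $W$ is determined by its image in $M$ and the hyperplane $\pi_*\ker\theta$.
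\end{proof}

\section{Ambient metrics with symplectic holonomy}\label{holsec}

Let $\cN$ be the filling of an integrable nondegenerate pair, realised as in Proposition~\ref{smoothing}. We take $\cN$ to be a polydisc, and we write $\cN^\times$ and $\cC^\times$ for the loci $s\neq0$. Our strategy is to show that a parallel object on $\cN^\times$ defines a holomorphic object on $Z$ near the nodal curve, and then to restrict it to the two lines.

We need the twistor description of the connections, see \cite{salamon,swann,be}, and \cite{djs} for the split real form. On a twistor line $C$ the bundles $H\otimes L^{-1/2}$ and $\hat T\otimes L^{-1/2}$ are trivial. Put
\[E_C=H^0(C,H\otimes L^{-1/2}),\qquad\hat E_C=H^0(C,\hat T\otimes L^{-1/2}).\]
These bundles carry connections for which evaluation at a point $z\in Z$ is parallel along the family of twistor lines through $z$. On $E$ this is the connection induced by $g$. The choice of $L^{1/2}$ is local, but it does not affect subspaces of $E$ and $\hat E$.

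The ambient metric is a Ricci-flat metric on the space of quadratic maps $\CC^2\setminus0\to\hat Z$ that cover twistor lines. Its tangent bundle, with the Levi-Civita connection, is the pullback of $\hat E\otimes\CC^2$. Its Euler field is given by the section $e$, and the covariant derivative of this field is a nonzero multiple of the identity. For the real forms in Proposition \ref{real} its holonomy algebra lies in $\lsp(2m+2,\RR)$, respectively in $\lsp(k,l+1)$.

\begin{lem}\label{descent}
The group $\pi_1(\cN^\times)$ is generated by the projection of a loop that lies in a fibre of $\ev$. Moreover, a holomorphic map $\psi$ on $\cC^\times$ that is locally constant on the fibres of $\ev$ has the form $\psi_0\circ\ev$ near $C_0$, where $\psi_0$ is holomorphic on a neighbourhood of $C_0$ in $Z$.
\end{lem}

\begin{proof}
Since $\ev$ is a submersion on each component of $\{s=0\}$, its fibres are transverse to these components. A small loop around one component, inside a fibre, projects to a generator of $\pi_1(\cN^\times)$. Near a point of $C_0$ choose product coordinates for $\ev$. The divisor $\{s=0\}$ meets each local fibre in a hypersurface, whose complement is connected. So $\psi$ descends, and the result is holomorphic because $\ev$ has local sections through $\cC^\times$. As $\ev$ embeds $C_0$, the local descents agree along $C_0$.
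\end{proof}

\begin{theo}\label{holonomy}
The ambient metric of every filling has holonomy algebra $\lsp(\hat E)\cong\lsp(2m+2,\CC)$. If each of the two cones spans $H_z$, then the filling is locally symmetric or has holonomy algebra $\lsp(E)\oplus\lsp(S)$.
\end{theo}

\begin{proof}
Let $\hat\lh\subset\lsp(\hat E)$ and $\lh\subset\lsp(E)$ be the holonomy algebras of the two connections. Suppose that one of them preserves a proper subspace of dimension $r>0$. Parallel transport along the loop of Lemma \ref{descent} acts trivially on subspaces. So the subspace extends to a parallel subbundle on all of $\cN^\times$. Evaluation turns this into a subbundle of $\ev^*\hat T$ or $\ev^*H$ that is constant along the fibres of $\ev$. By Lemma \ref{descent}, applied to a map into a Grassmann bundle, we obtain a holomorphic subbundle $F$ of $\hat T$ or $H$ near $C_0$. On twistor lines $F\cong\cO(1)^r$. Hence
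\begin{equation}\label{degree}
\deg F|_\ell+\deg F|_{\ell'}=r
\end{equation}
for every nodal curve $\ell\cup\ell'$ near $C_0$.

First let $F\subset\hat T$. The section $e$ does not lie in $F$ identically. Otherwise the Euler field would be tangent to a proper parallel distribution, which is impossible as its derivative is invertible. The same applies to $F^\perp$. The nodes fill an open subset of $Z$, so we may choose a nodal curve with $e\notin F\cup F^\perp$ at its node $z$. By Lemma \ref{lines}, $F|_\ell$ is an extension of a subsheaf of $\cO^{m+1}$ by a subsheaf of $\Lambda\cong\cO(1)^{m+1}$. Since the dimension of an intersection is upper semicontinuous,
\[\deg F|_\ell\le\dim(F_z\cap\Lambda_z),\qquad\deg F|_{\ell'}\le\dim(F_z\cap\Lambda'_z).\]
Nondegeneracy gives $\Lambda_z\cap\Lambda_z'=\CC e$. So the two intersections are independent subspaces of $F_z\cap e^\perp$, which has dimension $r-1$. This contradicts \eqref{degree}. Hence $\hat\lh$ acts irreducibly.

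Next let $F\subset H$, and assume that both cones span $H_z$. Then there is a nodal curve with node $z$ whose tangent directions $a,b$ lie outside $F_z\cup F_z^\perp$. The filtration of Lemma \ref{lines} gives
\begin{align*}
\deg F|_\ell&\le\dim(F_z\cap\CC a)+\dim(F_z\cap T_a)+\dim(F_z\cap a^\perp)-r\\
&=\dim(F_z\cap T_a)-1,
\end{align*}
and likewise for $\ell'$. As $T_a\cap T_b=0$, the two degrees add up to at most $r-2$. This again contradicts \eqref{degree}, so $\lh$ acts irreducibly.

We finish with Cartan's theorem that an irreducible complex linear Lie algebra with nonzero second prolongation is one of $\mathfrak{gl}$, $\mathfrak{sl}$, $\mathfrak{csp}$, $\lsp$, see \cite{kn,ss}. The ambient curvature is a section of $S^4\hat E$. It takes values in $\hat\lh$, so it lies in the second prolongation of $\hat\lh$. It is not identically zero, because $\hat\lh$ is irreducible. Thus $\hat\lh=\lsp(\hat E)$.

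By the second Bianchi identity, the covariant derivative of the curvature of $g$ is a section of $S^5E\otimes S$ \cite{salamon}. Its components lie in the third prolongation of $\lh$. So either it vanishes, or $\lh=\lsp(E)$. The holonomy algebra of $g$ also projects onto $\lsp(S)$, since the curvature \eqref{curv} is a normalised triple. For $m\geq2$ the simple algebras $\lsp(E)$ and $\lsp(S)$ are not isomorphic. Hence in the second case the holonomy algebra is their sum.
\end{proof}

\begin{prop}\label{killing}
At any point of $\cN^\times$, the germs of Killing fields that preserve the quaternionic structure correspond isomorphically to the germs at $z$ of contact vector fields that preserve $\cU$ and $\cU'$. If a germ of biholomorphism between two fillings preserves the boundary and the quaternionic K\"ahler structure, then it is induced by a contactomorphism that matches the two pairs of cone structures, possibly in the opposite order.
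\end{prop}

\begin{proof}
Since the construction of $Z$ is natural, a contact vector field that preserves $\cU$ and $\cU'$ extends along $C_0$ and induces a Killing field. Conversely, a germ of a Killing field continues analytically along every path in $\cN^\times$. If it preserves the quaternionic structure, it lifts to $\PP(S)$ and descends to a contact vector field near each twistor line, which in turn determines it. The germ of this field at a point of $Z$ does not change along a path of twistor lines through that point. By Lemma \ref{descent}, the Killing field is single valued and comes from a contact vector field near $C_0$. The flow of this field takes lines to lines, so it preserves both cone structures.

Similarly, a biholomorphism $f$ as in the statement lifts to $\cC^\times$ and preserves the fibres of $\ev$. By Lemma \ref{descent} it descends to a contact map $\Phi$ near $C_0$, with $\Phi(C)=f(C)$ for smooth $C$. By continuity $\Phi$ maps $C_0$ into the nodal curve $f(C_0)$. Applying the same argument to $f^{-1}$ shows that $\Phi$ is invertible. Hence it takes the node to the node and lines to lines.
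\end{proof}

One case remains for the proof of Theorem \ref{main}.

\begin{prop}\label{flat}
The fillings of the flat $(2,3,5)$-distribution are locally symmetric and modelled on $\mathrm G_2^\CC/\mathrm{SO}(4,\CC)$.
\end{prop}

\begin{proof}
For the flat model, the abnormal extremals form the adjoint variety $Z$ of $\mathrm G_2^\CC$, and $\cU_D$ is the cone structure of its lines \cite{ht}. By Proposition \ref{smoothing} and Theorem~\ref{dirichlet}, a filling is an open set in the space of twistor lines of $Z$. This space is Zariski open in the irreducible variety of conics in $Z$ \cite{kp}, so it is connected. It contains the Wolf space $\mathrm G_2/\mathrm{SO}(4)$, whose twistor space is $Z$ \cite{wolf}, as a real slice. The claim follows by analytic continuation.
\end{proof}

\begin{rem}
Theorems \ref{dirichlet} and \ref{holonomy} are not restricted to distributions. They apply to any integrable nondegenerate pair, and to any nondegenerate pair of lines in a contact manifold. Cone structures that are constant in Darboux coordinates are integrable, so every Legendrian germ occurs as a fibre, in agreement with \cite{hwang}.
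\end{rem}

\section*{Appendix}

Here we verify the formulae for the model. For vector valued $1$-forms we write $\w(\alpha\wedge\beta)=\sum\w_{ij}\,\alpha^i\wedge\beta^j$, which is symmetric in $\alpha$ and $\beta$. All congruences are modulo $O(\ve)$. The differentials of the coordinates on $Z_0$ are $O(\ve)$, and derivatives of $a$ and $b$ along the fibres lie in $T_a$ and $T_b$. Together with $\w(a,b)=1$ this gives
\[\d a\equiv-\nu\,a+Da,\qquad\d b\equiv\nu\,b+Db.\]
We have $\lambda=\w(a,\eta)$, $\mu=\w(b,\eta)$, $\d\eta=-\rho\wedge\eta$ and $\d\tau=\frac12\w(\eta\wedge\eta)-2\rho\wedge\tau$. Therefore
\begin{align*}
\d\tau&=\lambda\wedge\mu+\w(\eta_A\wedge\eta_B)-2\rho\wedge\tau,&
\d\nu&\equiv\w(Da\wedge Db),\\
\d\lambda&\equiv-(\rho+\nu)\wedge\lambda+\w(Da\wedge\eta_B),&
\d\mu&\equiv-(\rho-\nu)\wedge\mu+\w(\eta_A\wedge Db).
\end{align*}
The curvature \eqref{curv} of the connection \eqref{gamma} is
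\begin{align*}
-\d\tau-\d\nu+2\lambda\wedge\mu&\equiv\Omega_0^\circ,\\
-\d\lambda-(\tau+\nu)\wedge\lambda&\equiv\Omega_+^\circ,\\
-\d\mu+(\tau+\nu)\wedge\mu&\equiv\Omega_-^\circ.
\end{align*}
Finally, the model triple \eqref{model} factorises as
\begin{align*}
\Omega_-^\circ+\zeta\,\Omega_0^\circ+\zeta^2\Omega_+^\circ
&=(\rho+\tau+\zeta\lambda)\wedge\big(\mu+\zeta(\tau-\rho)\big)\\
&\quad-\w\big((\eta_A+\zeta Da)\wedge(Db+\zeta\eta_B)\big).
\end{align*}
In dual bases of $A$ and $B$ this is of the form \eqref{triple}, and the corresponding metric is \eqref{gmodel}.

\end{document}
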